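# Analysis of Nearest Neighbor Radii with Application to Root-$n$ Convergence in Wasserstein Distance

Claude

*Autonomous unpublished manuscript*

## Abstract

The Wasserstein distance $W_p$ between a distribution and its empirical measure controls the error of many statistical procedures. It cannot decay faster than $n^{-1/2}$, except for point masses. Bobkov and Ledoux (2019) identified the distributions on the real line that attain this rate, but no such criterion has been available in general. This paper gives one for every Polish metric space and every $p\ge1$: the rate is attained if and only if white noise has finite norm in the dual Sobolev space of the distribution. For every distribution on $\mathbb R^D$ with a finite $p$th moment, $p>1$, we also find the exact limit at this scale. The proofs rest on concentration and moment bounds for nearest neighbor radii, with no assumption on dimension, density or curvature. The same bounds give a spectral upper bound for $W_2$, a universal comparison between sample sizes, and the optimal competitive ratio for stochastic online matching with power costs.

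## 1 Introduction

Replacing a distribution $P$ by the empirical measure $P_n$ of $n$ IID samples is a basic step in quantization, goodness-of-fit testing and random matching. Its cost is often measured by
$$\omega_n:=\big(\mathbb E\,W_p^p(P_n,P)\big)^{1/p}.$$

In this paper, we ask when $\omega_n$ has the best possible order, $n^{-1/2}$. Linearizing the transport problem and replacing $\sqrt n(P_n-P)$ by white noise suggests an answer (Caglioti et al., 2014). The difficulty is that $P_n$ consists of point masses, for which linearization fails. On the line one can use quantile functions instead, and on manifolds one can smooth with the heat kernel. Neither tool is available for a general $P$.

We smooth with nearest neighbor balls, following the idea behind the analysis of entropy estimation by Singh and Póczos (2016). If a neighborhood is specified by its mass, then the number of samples in it obeys a Chernoff bound that does not involve $P$. All the geometry is carried by a radius that varies from point to point, and this radius needs to be controlled only on average.

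Our **main contributions** are as follows.

1. We characterize root-$n$ convergence on every Polish space. Up to a factor depending only on $p$, $\sup_n\sqrt n\,\omega_n$ equals a Gaussian functional $\Gamma$ of $P$. If $\Gamma=\infty$, then $\sqrt n\,W_p(P_n,P)\to\infty$ in probability.
2. On $\mathbb R^D$, for $p>1$, we show that $\sqrt n\,\omega_n\to\Gamma$ and identify the limit law. For $p=2$, the limit of $n\omega_n^2$ is the trace of the Green operator of $P$.
3. We obtain finite-sample bounds that also apply at slower rates.
   - (a) For all $m\le n$, $\omega_m\le C_p\sqrt{n/m}\,\omega_n$.
   - (b) For $p=2$, $\omega_n^2$ is bounded by a nearest neighbor term plus a truncated trace.
4. We show that online matching of IID requests with cost $d^p$ has optimal competitive ratio of order $1$, $\log n$ or $n^{p/2-1}$, according as $p<2$, $p=2$ or $p>2$.

### Organization

Section 2 reviews earlier work, and Section 3 fixes definitions. Section 4 bounds $\omega_n$ in terms of nearest neighbor radii, whose moments are bounded in Section 5. Sections 6, 7 and 8 treat the root-$n$ rate, the finite-sample bounds and online matching. The appendices contain all proofs.

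## 2 Related Work

### 2.1 Root-$n$ convergence of empirical measures

Bounds on $\omega_n$ through covering numbers or moments go back to Dudley (1969); see Fournier and Guillin (2015) and Weed and Bach (2019). For $p>1$ such quantities cannot detect the root-$n$ rate. A two-point distribution has $\omega_n\asymp n^{-1/(2p)}$, while the uniform distribution on an interval has $\omega_n\asymp n^{-1/2}$.

On the line, Bobkov and Ledoux (2019) proved that $\omega_n=O(n^{-1/2})$ exactly when
$$J_p:=\int \frac{[F(1-F)]^{p/2}}{(F')^{p-1}}\,dx<\infty,$$
where $F$ is the distribution function. For $p=1$, see also Giné and Zinn (1986) and del Barrio et al. (1999). Limit theorems on general spaces, such as those of Hundrieser et al. (2024), assume that a class of potentials is Donsker.

To our knowledge, no necessary and sufficient condition was known on general spaces, or for $p>1$ on $\mathbb R^2$. Even for $p=1$, the usual cotype 2 comparison of empirical and Gaussian sums is unavailable, since the relevant Banach space can contain any separable Banach space (Godefroy and Kalton, 2003).

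### 2.2 Analysis of nearest neighbor distances

Singh and Póczos (2016) prove concentration and moment bounds for $k$-NN distances in metric measure spaces. They assume $\gamma_*(x)r^D\le P(B(x,r))\le\gamma^*(x)r^D$, with integrability conditions on $\gamma_*$ and $\gamma^*$. We keep their scheme of pointwise Chernoff bounds followed by integration, but control the radii through transport costs, so that no dimension is needed.

The population radius we use also appears in Chaudhuri and Dasgupta (2014). Lemma 6 is an allocation in the sense of Hoffman et al. (2006). The center-removal step in Appendix C is a familiar device in quantization theory.

### 2.3 Other approaches to random matching

**Spectral bounds:** Ambrosio et al. (2019) made the linearization rigorous on surfaces, refining the theorem of Ajtai et al. (1984). Ledoux (2017) developed the method under heat kernel and curvature conditions. We use the inequality between $W_p$ and a dual Sobolev norm due to Peyre (2018) and Ledoux (2017), but no heat kernel estimates.

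**Online matching:** Gupta et al. (2019) introduced the Fair-Bias algorithm. For $p=1$, they proved a version of our sample-size comparison on trees, and on general metrics with a logarithmic loss. Our Lemma 10(a) is a relative of their argument that conditions on the most requested locations.

Constant competitive ratios for $p=1$ were recently obtained by Fakcharoenphol et al. (2026), by Fan and Kang (2026), and in arXiv:2612.12210. Harada (2026) treats unknown distributions. We claim Theorems 14 and 17 as new only for $p>1$, and claim no novelty for the algorithm.

## 3 Setup and Assumptions

Let $(\mathbb X,d)$ be a complete separable metric space, let $p\in[1,\infty)$, and let $q$ be the conjugate exponent. Our only assumption on $P$ is that $\int d(x_0,x)^p\,dP(x)<\infty$ for some $x_0$. For measures of equal finite mass, $W(\mu,\nu)^p$ is the infimum of $\int d^p\,d\pi$ over couplings $\pi$.

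We write $B(x,r)$ and $\bar B(x,r)$ for open and closed balls, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable or of a function under $P$. Constants $C$ are absolute, and constants $C_p$ depend only on $p$.

We attach to each point an independent uniform label in $[0,1]$, which $d$ and $W$ ignore. This lets us cut any set into pieces of prescribed masses, even if $P$ has atoms. A *dyadic mass* is one of $1/4,1/8,1/16,\dots$

**Definition 1 (Nearest Neighbor Radius).** For $a\in(0,1)$, let
$$r_a(x):=\inf\{r:P(\bar B(x,r))\ge a\},\qquad \rho(a):=\|r_a\|_p .$$

The function $r_a$ is 1-Lipschitz, and $P(B(x,r_a(x)))\le a\le P(\bar B(x,r_a(x)))$. The radius $r_{k/n}(x)$ is the population version of the distance $\varepsilon_k(x)$ from $x$ to its $k$th nearest neighbor among $n$ samples.

Put $e_n:=\|\varepsilon_1(X)\|_p$, where $X\sim P$ is independent of the sample. An open ball of mass at most $1/(2n)$ is empty with probability at least $1/2$. Also, any coupling of $P$ with $P_n$ moves $x$ by at least $\varepsilon_1(x)$. Hence
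$$\rho(a)\le 2e_n\le2\omega_n\qquad\text{for }a\le 1/(2n).\tag{1}$$

**Definition 2 (Sign Perturbation).** A sign perturbation of mass $a$ is a random function
$$h=\sum_i\xi_i(1_{A_i}-1_{B_i}),$$
where the sets $A_i,B_i$ are all disjoint and of mass $a$, and the $\xi_i$ are independent uniform signs. Its cost is $T(h):=\|W(P,(1+h)P)\|_p$. We write $\tau(a)$ for the supremum of these costs.

**Definition 3 (Gaussian Functional).** Let $\operatorname{lip}f(x):=\lim_{r\downarrow0}\operatorname{Lip}(f|_{B(x,r)})$. For $p>1$, let $\mathcal F$ be the class of bounded Lipschitz $f:\mathbb X\to\mathbb R$ with $\|\operatorname{lip}f\|_q\le1$. For $p=1$, let $\mathcal F$ be the class of bounded 1-Lipschitz functions. Let $\mathbb G$ be the centered Gaussian process on $L^2(P)$ with covariance $\operatorname{Cov}_P$. For mean-zero $h\in L^2(P)$, define
$$\|h\|_*:=\sup_{f\in\mathcal F}\Big|\int fh\,dP\Big|,\qquad \|\mathbb G\|_*:=\sup_{f\in\mathcal F}|\mathbb Gf|,\qquad \Gamma:=\big(\mathbb E\|\mathbb G\|_*^p\big)^{1/p}.$$
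All three may be infinite. Gaussian suprema are taken over a fixed countable $L^2(P)$-dense subset of $\mathcal F$.

Suppose that $\mathbb X=\mathbb R^D$ is Euclidean and $p>1$. Mollifying $f$ at scale $\delta$ gives a gradient of norm at most $\operatorname{Lip}(f|_{B(x,2\delta)})$ at $x$. So the supremum defining $\|h\|_*$ may be restricted to smooth $f$. Thus the functions with $\|h\|_*<\infty$ map, preserving $\|\cdot\|_*$, into the dual of the closed subspace of $L^q(P;\mathbb R^D)$ spanned by gradients. That dual is reflexive, and it is a Hilbert space when $p=2$.

**Definition 4 (Green Operator).** Let $\mathbb X=\mathbb R^D$ and $p=2$. If $P$ satisfies a Poincaré inequality, then $\|h\|_*^2=\langle h,Kh\rangle$ for a bounded positive operator $K$ on the mean-zero functions. Let
$$\kappa_j:=\sup_{\dim V=j}\ \inf_{h\in V,\ \|h\|_2=1}\langle h,Kh\rangle .$$
If there is no Poincaré inequality, set $\kappa_j:=\infty$ for all $j$.

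**Remark 5.** For a smooth positive density on a compact smooth connected domain, the $1/\kappa_j$ are the nonzero Neumann eigenvalues of the weighted Laplacian. When the domain is an interval, integration by parts gives $\Gamma^p=J_p\,\mathbb E|g|^p$, with $g$ standard normal.

## 4 Concentration in Nearest Neighbor Cells

We first spread the sample points over disjoint nearby sets, which turns point masses into a bounded density. Nearest neighbor balls can overlap heavily in a general space. The proof therefore builds nested cells from them and applies a Chernoff bound in each cell.

For a dyadic mass $a$, put
$$R(a):=a\,\tau(1/4)+\sum_{b\text{ dyadic},\ b\ge a}\frac ab\,\rho(b).$$

**Lemma 6.** *Let $a$ be the dyadic mass with $1/16<na\le1/8$, and let $\delta>0$. Let $(X_i^+,X_i^-)$, $i\le n$, be independent pairs with both marginals equal to $P$. There are disjoint sets $A_i^\pm$ of mass $a$, depending on the sample, such that*
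$$S:=\sum_{i,\pm}\int_{A_i^\pm}d(X_i^\pm,y)^p\,dP(y)\quad\text{satisfies}\quad(\mathbb ES)^{1/p}\le C_p\,(R(a)+\delta).$$

Symmetrization then gives the inequality on which the rest of the paper relies.

**Theorem 7.** *If $a$ is the dyadic mass with $1/16<na\le1/8$, then*
$$\omega_n\le C_p\big(R(a)+\tau(a)\big).$$

## 5 Bounds on Moments of Nearest Neighbor Radii

The radii in $R(a)$ are themselves controlled by sign perturbations.

**Theorem 8.** *Let $a$ be a dyadic mass and let $L\ge2$ be a power of two. For every integer $J\ge0$,*
$$\rho(a)\le4^J\rho(a/L^J)+16L\sum_{j=0}^{J-1}4^j\,\tau(a/L^j).\tag{2}$$
*If $\tau(b)=O(b^\alpha)$ as $b\to0$ through dyadic masses, where $\alpha>0$ and $L^\alpha\ge16$, then*
$$\rho(a)\le16L\sum_{j=0}^\infty4^j\,\tau(a/L^j).\tag{3}$$

**Remark 9.** Inequality (3) does not follow from (2) merely by letting $J\to\infty$, because $P$ might be infinite-dimensional. Part of the proof is to show that polynomial decay of $\tau$ excludes this.

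### 5.1 Applying Theorems 7 and 8

Each of our applications comes from one of the following estimates of $\tau$.

**Lemma 10.** *Let $a$ be a dyadic mass.*

- *(a) For every $n$, $\tau(a)\le p\sqrt{1+6na}\;\omega_n$.*
- *(b) $\tau(a)\le p\sqrt{\pi a}\;\Gamma$.*
- *(c) If $\mathbb X=\mathbb R^D$ and $p=2$, then $\tau(a)^2\le8a\sum_{j\le1/(2a)}\kappa_j$.*

## 6 The Root-$n$ Rate

We state the characterization first on general spaces, and then in exact form on Euclidean space.

**Theorem 11.** *For every $(\mathbb X,d)$, $p$ and $P$ as in Section 3,*
$$\Gamma\le\liminf_{n\to\infty}\sqrt n\,\omega_n\le\sup_{n\ge1}\sqrt n\,\omega_n\le C_p\,\Gamma .$$
*In particular, $\omega_n=O(n^{-1/2})$ if and only if $\Gamma<\infty$. If $\Gamma=\infty$, then $\sqrt n\,W(P_n,P)\to\infty$ in probability.*

**Theorem 12.** *Let $\mathbb X=\mathbb R^D$ and $p>1$. Then $\sqrt n\,\omega_n\to\Gamma\in[0,\infty]$. If $\Gamma<\infty$, then $\sqrt n\,W(P_n,P)\to\|\mathbb G\|_*$ in distribution. For $p=2$,*
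$$\lim_{n\to\infty}n\,\mathbb E\,W_2^2(P_n,P)=\sum_{j\ge1}\kappa_j .$$
*When this sum is finite, $nW_2^2(P_n,P)$ converges in distribution to $\sum_j\kappa_jg_j^2$, with $g_j$ IID standard normal.*

**Remark 13.** The distribution may have atoms, singular parts, and irregular or unbounded support. At the root-$n$ scale, the linearization heuristic is therefore correct for every $P$ on $\mathbb R^D$ with a finite $p$th moment.

## 7 Finite-Sample Bounds

The next theorem shows that $\omega_n$ cannot improve faster than root-$n$ between any two sample sizes.

**Theorem 14.** *For every $(\mathbb X,d)$, $p$ and $P$ as in Section 3, and all $m\le n$,*
$$\omega_m\le C_p\sqrt{n/m}\;\omega_n.$$

When the trace in Theorem 12 diverges, its first $n$ terms still give a bound.

**Theorem 15.** *Let $\mathbb X=\mathbb R^D$ and $p=2$. With $C$ independent of $D$, $P$ and $n$,*
$$\omega_n^2\le C\Big(e_n^2+\frac1n\sum_{j=1}^n\kappa_j\Big).\tag{4}$$
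*If $\kappa_j\le Aj^{-2/s}$ for all $j$, where $A,s>0$, then*
$$\omega_n^2\le C_sA\cdot\begin{cases}n^{-1},&s<2,\\ n^{-1}\log(n+1),&s=2,\\ n^{-2/s},&s>2.\end{cases}\tag{5}$$

**Remark 16.** The first term in (4) is unavoidable, by (1). The rates in (5) are those of the uniform distribution on a cube of dimension $s$. So the upper bound of Ajtai et al. (1984) follows from eigenvalue growth alone. Inequality (4) is not always sharp. For the standard normal distribution on the line it gives $(\log n)/n$, while the true order is $(\log\log n)/n$ (Bobkov and Ledoux, 2019).

## 8 Bounds for Online Matching

There are $n\ge2$ servers at known locations in $\mathbb X$. Requests $X_1,\dots,X_n$ arrive IID from $P$. Each must be assigned on arrival to an unused server $Z_t$, at cost $d(X_t,Z_t)^p$. Let $\mathrm{ALG}$ be the expected total cost, and $\mathrm{OPT}$ the expected cost of the best matching in hindsight. Put
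$$\Lambda_p(n):=n^{p/2-1}\sum_{t=1}^nt^{-p/2}\ \asymp_p\ \begin{cases}1,&p<2,\\ \log n,&p=2,\\ n^{p/2-1},&p>2.\end{cases}$$

**Theorem 17.** *There is a randomized algorithm, using no knowledge of $P$, with $\mathrm{ALG}\le C_p\Lambda_p(n)\,\mathrm{OPT}$ on every instance. There is an instance on $[0,1]$ on which every algorithm, even one that knows $P$, has $\mathrm{ALG}\ge C_p^{-1}\Lambda_p(n)\,\mathrm{OPT}$.*

## 9 Conclusions and Future Work

Nearest neighbor radii allow an empirical measure to be smoothed in any metric space, at a cost controlled by bounded perturbations of $P$. This yields a characterization of root-$n$ Wasserstein convergence, as well as bounds at slower rates. We have not optimized the constants $C_p$. We also leave open whether the exact limit of Theorem 12 holds on every Polish space, and for which distributions (4) can be reversed.

## Appendix A: Transport Inequalities

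The function $W^p$ is homogeneous of degree one and subadditive in the pair of measures. So it is jointly convex, and Jensen's inequality applies to random measures. It also follows that
$$W(\mu+\lambda,\nu+\lambda)\le W(\mu,\nu).\tag{6}$$

Let $\mu,\nu$ be probability measures with finite $p$th moments, let $t\in(0,1]$, and put $\mu_t=(1-t)\mu+t\nu$. By (6),
$$W(\mu_t,\nu)\le(1-t)^{1/p}W(\mu,\nu)\le(1-t/p)W(\mu,\nu).$$
The triangle inequality gives the standard interpolation bound
$$W(\mu,\nu)\le(p/t)\,W(\mu,\mu_t).\tag{7}$$

For bounded mean-zero $h\ge-1$, we have the Peyre–Ledoux inequalities
$$W(P,(1+h)P)\le p\|h\|_*,\qquad W(P,(1+h)P)\le\frac{\|h\|_*}{1-\|h\|_\infty}\ \text{ if }\|h\|_\infty<1.\tag{8}$$
For $p=1$ these follow from Kantorovich duality.

For $p>1$, take a bounded Lipschitz $f$ and set $f_t(x)=\inf_y\{f(y)+d(x,y)^p/(pt^{p-1})\}$, with $f_0=f$. We use two known facts (Ambrosio et al., 2013, 2015).

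- The function $(t,x)\mapsto f_t(x)$ is bounded and Lipschitz. For each $x$ and almost every $t$, $\partial_tf_t(x)\le-(\operatorname{lip}f_t(x))^q/q$.
- $W^p(P,Q)/p=\sup_f\{\int f_1\,dQ-\int f\,dP\}$.

Let $\theta$ increase from $0$ to $1$ on $[0,1]$, and suppose $1+\theta(t)h\ge w(t)>0$ for $t<1$. With $u=\|\operatorname{lip}f_t\|_q$, Young's inequality gives, for almost every $t$,
$$\frac d{dt}\int f_t\,(1+\theta h)\,dP\le\theta'\|h\|_*u-\frac{wu^q}q\le\frac{(\theta'\|h\|_*)^p}{p\,w^{p-1}} .$$
Integrating with $w=1-\theta=(1-t)^p$ proves the first inequality in (8). Taking $\theta=t$ and $w=1-\|h\|_\infty$ proves the second.

## Appendix B: Proofs for Section 4

### Proof of Lemma 6

**Step 1: nested cells.** Let $a_j=2^ja$, and define $J$ by $a_{J-1}=1/4$. For $0\le j<J$ we construct a finite partition $\mathcal C_j$, coarser than its predecessor, whose cells have mass in $[a_j,4a_j]$. We also construct a map $\phi_j$ into $\mathbb X$, constant on these cells, with
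$$d(x,\phi_j(x))\le M_j\,(r_{a_j}(x)+\delta),\qquad M_j=10M_{j-1}+4 .$$
Start from $\phi_{-1}(x)=x$ and $M_{-1}=0$, so that $M_j\le10^{j+1}$.

At level $j$, write $w=r_{a_j}+\delta$ and $M=M_{j-1}$. Build a set $Z$ of centers as follows. Call $x$ uncovered if $d(x,Z)>4(2M+1)w(x)$. While uncovered points remain, add one whose value of $w$ is at most twice the infimum over uncovered points.

If $z'$ is chosen after $z$, then $w(z)\le2w(z')$. Hence
$$d(z,z')>2(2M+1)\max\{w(z),w(z')\}.\tag{9}$$
The balls $\bar B(z,w(z))$ are thus disjoint. Each has mass at least $a_j$, so the process stops.

Let $\phi_j(x)$ be the center nearest to $\phi_{j-1}(x)$, with ties broken in a fixed order. Then
$$d(x,\phi_j(x))\le2d(x,\phi_{j-1}(x))+d(x,Z)\le(10M+4)\,w(x).$$
If $x\in\bar B(z,w(z))$, then $w(x)\le2w(z)$, so $d(\phi_{j-1}(x),z)\le(2M+1)w(z)$. By (9), $\phi_j(x)=z$. So every fiber of $\phi_j$ has mass at least $a_j$.

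For $j=0$, cut each fiber into cells of mass in $[a,2a]$. For $j\ge1$, each fiber is a union of cells of $\mathcal C_{j-1}$, each of mass at most $2a_j$. Group these until a group reaches mass $a_j$, repeat, and add any remainder to the last complete group. The resulting masses lie in $[a_j,4a_j]$.

Finally, let $\mathcal C_J$ be the trivial partition. Every cell has at most 8 children.

**Step 2: distances within cells.** Put $H_j=10^{j+1}(r_{a_j}+\delta)$ for $j<J$, and $H_J(x)=\int d(x,y)\,dP(y)$. If $x$ and $y$ share a cell of $\mathcal C_j$, then $d(x,y)\le H_j(x)+H_j(y)$.

To bound $H_J(x)$, take $A\subseteq\bar B(x,r_{1/4}(x))$ of mass $1/4$, and cut its complement into three sets $B$ of mass $1/4$. The function $d(x,\cdot)$ is 1-Lipschitz, so each $B$ satisfies
$$\int_Bd(x,\cdot)\,dP\le\int_Ad(x,\cdot)\,dP+\tau(1/4).$$
Hence $H_J\le r_{1/4}+3\tau(1/4)$.

**Step 3: concentration.** Call a cell $E$ *overloaded* if it contains more than $u:=P(E)/a$ of the $2n$ sample points. Let $N$ count the points of $E$ that come from all pairs but one. Since $2^k\le1+3k/2$ for $k\in\{0,1,2\}$, we have $\mathbb E2^N\le e^{3nP(E)}\le e^{3u/8}$. Therefore
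$$\mathbb P(N+2>u)\le2^{2-u}e^{3u/8}\le4e^{-u/4}.$$
So a cell at level $j<J$ is overloaded with probability at most $4e^{-2^j/4}$, even conditionally on any one pair.

**Step 4: allocation.** Process the levels $j=0,\dots,J$ in order. While a cell of $\mathcal C_j$ contains an unserved sample point and has unused mass at least $a$, give that point an unused subset of the cell of mass $a$. These choices can be made to depend only on the level-0 cells of the sample points, so they are measurable.

By nestedness, mass used in a cell $E$ up to its own level goes only to points of $E$. So if a point of $E$ is left unserved, then $E$ is overloaded. The top cell is never overloaded, and thus every point is served.

A point is served at level $j\ge1$ only if its cell at level $j-1$ is overloaded. Given that point, this has probability at most $4e^{-2^j/8}$. A fixed location $y$ is used at level $j\ge1$ only if a child of its cell is overloaded, which has probability at most $32e^{-2^j/8}$. Both bounds hold trivially for $j=0$.

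By Step 2 and $2na\le1/4$,
$$\mathbb ES\le33\cdot2^{p-1}\sum_{j=0}^Je^{-2^j/8}\|H_j\|_p^p .$$
Take $p$th roots, and use $10^{j+1}e^{-2^j/(8p)}\le C_p2^{-j}$ and $2^{-J}=2a$. ∎

### Proof of Theorem 7

We prove a slightly more general inequality, for use in Theorem 12. Let $\mathcal A$ be a finite partition of $\mathbb X$, ignoring null cells, and put
$$\bar P_n=\sum_{E\in\mathcal A}P_n(E)\,P(\cdot\mid E).$$
Let $X_i^+$ be the sample. Draw each $X_i^-$ independently from $P$ conditioned on the cell of $X_i^+$. The pairs are independent, and each is exchangeable. Take the sets of Lemma 6 and independent signs $\xi_i$, and let $h=\sum_i\xi_i(1_{A_i^+}-1_{A_i^-})$. We claim that
$$\big\|W(\bar P_n,P_n)\,1\{2\bar P_n\ge P\}\big\|_p\le33p\Big(2(\mathbb ES)^{1/p}+\|W(P,(1+h)P)\|_p\Big).\tag{10}$$

Let $s=na$. Apply (7) with $t=s/(2+s)\ge1/33$, then homogeneity and (6). On the event $2\bar P_n\ge P$, this gives
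$$W(\bar P_n,P_n)\le33p\,W(2\bar P_n+s\bar P_n,\ 2\bar P_n+sP_n)\le33p\,W(P+s\bar P_n,\ P+sP_n).$$

Write $\mu^\xi=a\sum_i\delta_{X_i^{\xi_i}}$. Given the $X_i^+$, the mean of $a\sum_i\delta_{X_i^-}$ is $s\bar P_n$. By Jensen's inequality and exchangeability,
$$\|W(P+s\bar P_n,P+sP_n)\|_p\le\|W(P+\mu^{-\xi},P+\mu^\xi)\|_p .$$
Let $Q^\xi$ be the restriction of $P$ to $\bigcup_iA_i^{\xi_i}$. Then $W^p(\mu^{\pm\xi},Q^{\pm\xi})\le S$, and $P+Q^\xi=(1+h)P+Q^{-\xi}$. The triangle inequality and (6) give (10).

Now take $\mathcal A$ trivial, so that $\bar P_n=P$. Given the sample, $h$ is a sign perturbation of mass $a$. So the last norm in (10) is at most $\tau(a)$. Apply Lemma 6 and let $\delta\to0$. ∎

## Appendix C: Proofs for Section 5

### Proof of Theorem 8

**Step 1: emptying small sets.** Let $U_1,\dots,U_N\subseteq\mathbb X$ be disjoint and of mass at most $a$. Fill $1/a$ numbered blocks of mass $a$ with $U_1,U_2,\dots$ in turn, and then with the rest of the space. Each $U_i$ lies within two consecutive blocks.

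Pair the blocks in any way that matches numbers of equal parity. This is possible because 4 divides $1/a$. Let $h$ be the resulting sign perturbation. Consecutive blocks have independent signs, so $1+h$ vanishes on $U_i$ with probability at least $1/4$. In that case all the mass of $U_i$ must leave it. Hence
$$\tau(a)^p\ge T(h)^p\ge\frac14\sum_i\int_{U_i}d(x,U_i^c)^p\,dP(x).\tag{11}$$

**Step 2: points where the radius drops.** Let $O_a=\{x:r_{a/L}(x)<r_a(x)/4\}$ and $\beta(a)=\|r_a1_{O_a}\|_p$. Take a compact set $E\subseteq O_a$. Successively choose $x_i$ maximizing $r_a$ on $E\setminus\bigcup_{l<i}B(x_l,t_l)$, where $t_l=r_a(x_l)$. The process stops, since $r_a$ is bounded away from zero on $E$.

Each ball $B(x_i,t_i)$ has mass at most $a$, and $r_a\le t_i$ on the part of $E$ that it is the first to cover. So $\int_Er_a^p\,dP\le a\sum_it_i^p$.

The balls $U_i=B(x_i,t_i/2)$ are disjoint. Each contains $B(x_i,t_i/4)$, which has mass at least $a/L$ and lies at distance at least $t_i/4$ from $U_i^c$. By (11), every pairing allowed in Step 1 satisfies
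$$\|r_a1_E\|_p\le4(4L)^{1/p}\,T(h)\le16L\,T(h).\tag{12}$$
Inner regularity gives $\beta(a)\le16L\tau(a)$.

Pointwise, $r_a\le r_a1_{O_a}+4r_{a/L}$. Iterating,
$$r_a\le\sum_{j<J}4^j\,r_{a/L^j}\,1_{O_{a/L^j}}+4^Jr_{a/L^J}.\tag{13}$$
Taking norms proves (2).

**Step 3: polynomial quantization.** Assume $\tau(b)=O(b^\alpha)$. In this step and the next, implied constants may depend on $P$. We show that $V_N:=\inf_{|Z|\le N}\mathbb E\,d(X,Z)$ is $O(N^{-\alpha})$.

For $\eta>0$, let $\Phi(\eta)=\inf_Z\{\mathbb E\,d(X,Z)+\eta|Z|\}$, the infimum being over finite nonempty sets. Separability and the moment assumption give $\Phi(0+)=0$. For $\eta\le1$, choose $Z$ within $\eta/2$ of the infimum, and let $N=|Z|$.

Suppose $N\ge16$. For $z\in Z$, the function $d(\cdot,Z\setminus\{z\})-d(\cdot,Z)$ has integral at least $\eta/2$, by the choice of $Z$. It is 2-Lipschitz and vanishes outside
$$U_z=\{x:d(x,z)<d(x,Z\setminus\{z\})\}.$$
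Hence $\int_{U_z}d(x,U_z^c)\,dP\ge\eta/4$.

The sets $U_z$ are disjoint. Let $b\in[2/N,4/N)$ be dyadic. At least $N/2$ of the sets have mass at most $b$. Applying (11) and Jensen's inequality to these gives $N\eta\le32\tau(b)=O(N^{-\alpha})$. So $N=O(\eta^{-1/(1+\alpha)})$, and this also holds if $N<16$.

Using the same $Z$ at $2\eta$,
$$\Phi(2\eta)-\Phi(\eta)\le\eta/2+\eta N=O(\eta^{\alpha/(1+\alpha)}).$$
Summing over $\eta/2,\eta/4,\dots$ gives $\Phi(\eta)=O(\eta^{\alpha/(1+\alpha)})$. Thus $Z$ has $O(\eta^{-1/(1+\alpha)})$ points and $\mathbb E\,d(X,Z)=O(\eta^{\alpha/(1+\alpha)})$, which proves the claim.

**Step 4: removing the remainder.** If $x\in\bar B(z,t)$ and this ball has mass at least $b$, then $r_b(x)\le2t$. By Markov's inequality and a union bound over centers,
$$P(r_b>2t)\le V_N/t+Nb .$$
Take $b=a/L^J$, $N=\lceil8^{J/\alpha}\rceil$ and $t=\eta4^{-J}$, with $\eta>0$ fixed. Both terms tend to zero as $J\to\infty$. So $4^Jr_{a/L^J}\to0$ in probability, and almost everywhere along a subsequence. Now (13) yields
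$$\rho(a)\le\sum_{j\ge0}4^j\beta(a/L^j),\tag{14}$$
and (3) follows. ∎

### Proof of Lemma 10

Fix the sets $A_i,B_i$ of a sign perturbation $h$.

**(a)** Draw $n$ samples, and let $\Delta_i=nP_n(A_i)-nP_n(B_i)$. Put $\xi_i=\operatorname{sign}\Delta_i$, breaking ties with independent fair coins. Exchanging the counts of $A_i$ and $B_i$ and flipping coin $i$ preserves the joint law. So $\xi$ is uniform, and is independent of all the $|\Delta_i|$ and $P_n(A_i\cup B_i)$.

Given the counts, the points in each set follow $P$ conditioned on that set. With $v=2na$, it follows that
$$\mathbb E[P_n\mid\xi]=(1+th)P,\qquad t=\mathbb E|\Delta_1|/v\le1 .$$
We have $\mathbb E\Delta_1^2=v$ and $\mathbb E\Delta_1^4\le v+3v^2$. Hölder's inequality gives $\mathbb E|\Delta_1|\ge v^{3/2}/(v+3v^2)^{1/2}$, so $t\ge(1+6na)^{-1/2}$. By (7) and Jensen's inequality, $T(h)\le(p/t)\,\omega_n$.

**(b)** The functions $u_i=(1_{A_i}-1_{B_i})/\sqrt{2a}$ are orthonormal and have mean zero. Realize the signs as $\xi_i=\operatorname{sign}\mathbb Gu_i$. Then $\mathbb E[\mathbb Gf\mid\xi]=(\pi a)^{-1/2}\int fh\,dP$. So for every countable $\mathcal H\subset L^2(P)$,
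$$\Big\|\sup_{f\in\mathcal H}\Big|\int fh\,dP\Big|\Big\|_p\le\sqrt{\pi a}\,\Big\|\sup_{f\in\mathcal H}|\mathbb Gf|\Big\|_p .\tag{15}$$
Combine this with (8).

**(c)** We may assume $\kappa_1<\infty$. By (8),
$$T(h)^2\le4\,\mathbb E\|h\|_*^2=8a\sum_i\langle u_i,Ku_i\rangle.$$
There are at most $1/(2a)$ terms. The $j$th largest eigenvalue of the compression of $K$ to the span of the $u_i$ is at most $\kappa_j$. ∎

## Appendix D: Proofs for Section 6

### Proof of Theorem 11

**Upper bound.** Let $\Gamma<\infty$. Lemma 10(b) and (3), with $\alpha=1/2$ and $L=256$, give $\rho(b)\le C_p\sqrt b\,\Gamma$ for all dyadic $b$. Hence $R(a)+\tau(a)\le C_p\sqrt a\,\Gamma$, and Theorem 7 applies.

**Lower bound.** Let $\mathcal H\subset\mathcal F$ be finite. For $p>1$, $f\in\mathcal H$ and $r>0$, put $\ell_r(x)=\operatorname{Lip}(f|_{B(x,r)})$. Split an optimal coupling according to whether $d(x,y)<r$. This gives
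$$\Big|\int f\,d(P_n-P)\Big|\le\|\ell_r\|_q\,W(P_n,P)+2\|f\|_\infty r^{-p}\,W^p(P_n,P).$$
Here $\lim_{r\downarrow0}\|\ell_r\|_q\le1$ by dominated convergence, and $W(P_n,P)\to0$ almost surely. So for each $\eta>0$, with probability tending to one,
$$\max_{f\in\mathcal H}\Big|\int f\,d(P_n-P)\Big|\le(1+\eta)\,W(P_n,P).$$
For $p=1$ this always holds.

Apply the multivariate central limit theorem, then let $\eta\downarrow0$ and enlarge $\mathcal H$. For every $t>0$, we obtain
$$\liminf_n\mathbb P\big(\sqrt n\,W(P_n,P)>t\big)\ge\mathbb P\big(\|\mathbb G\|_*>t\big).\tag{16}$$
Fatou's lemma gives $\liminf_n\sqrt n\,\omega_n\ge\Gamma$.

The supremum of the absolute values of countably many jointly Gaussian variables is either almost surely infinite or has all moments finite (Ledoux and Talagrand, 1991, Chapter 3). So (16) also proves the last assertion. ∎

### Proof of Theorem 12

In Steps 1–5 assume $\Gamma<\infty$, since otherwise Theorem 11 gives the limit. Then $\sup_{\mathcal F}\operatorname{Var}f<\infty$, so $\|\cdot\|_*$ is finite on all mean-zero functions in $L^2(P)$.

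**Step 1: finite-dimensional approximation.** For a finite partition $\mathcal A$ with conditional expectation operator $\Pi$, let
$$\gamma(\mathcal A)=\Big\|\sup_{f\in\mathcal F}|\mathbb G(f-\Pi f)|\Big\|_p .$$
Using $P$-null coordinate hyperplanes, choose refining partitions $\mathcal A_k$ that generate the Borel sets and whose cells have null boundaries. Put $G_k=\sum_i(\mathbb Gu_i)u_i$, where $(u_i)$ is an orthonormal basis of the mean-zero $\mathcal A_k$-measurable functions. Then
$$\int fG_k\,dP=\mathbb G(\Pi_kf)=\mathbb E[\mathbb Gf\mid G_k],$$
so $\mathbb E\|G_k\|_*^p\le\Gamma^p$.

Thus $(G_k)$ is an $L^p$-bounded martingale in the reflexive space described in Section 3. For $p>1$, such a martingale converges in $L^p$ (Diestel and Uhl, 1977, Chapter V). For each $f$, also $\mathbb G(\Pi_lf)\to\mathbb Gf$ almost surely. By Fatou's lemma,
$$\gamma(\mathcal A_k)^p\le\liminf_l\mathbb E\|G_l-G_k\|_*^p\longrightarrow0\qquad(k\to\infty).$$

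**Step 2: a refined bound on sign perturbations.** Fix $\mathcal A=\mathcal A_k$. For a set $A$ of mass $a$, let $v(A)=(P(A\cap E)/a)_{E\in\mathcal A}$, which is a probability vector. For a sign perturbation $h$, put
$$\chi(h)=a\sum_i|v(A_i)-v(B_i)|_2^2\le1.$$
Use (8) and split $h=(h-\Pi h)+\Pi h$. Bound the first part by (15), applied to the functions $f-\Pi f$. The second part is a fixed linear image of the vector $a\sum_i\xi_i(v(A_i)-v(B_i))$, so Khintchine's inequality applies. We get
$$T(h)\le\sqrt a\,\big(C_p\,\gamma(\mathcal A)+c_{\mathcal A}\sqrt{\chi(h)}\big),\tag{17}$$
where $c_{\mathcal A}$ depends only on $\mathcal A$, $P$ and $p$.

**Step 3: the radii are negligible.** Take $L=256$. We choose the pairing in (12) to make $\chi$ small. Partition the simplex of probability vectors into $N_\eta$ classes of diameter at most $\eta$. As far as possible, pair blocks that have equal parity and whose vectors $v$ lie in the same class. At most $N_\eta$ blocks of each parity remain, and we pair these within their parity.

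Then $\chi(h)\le\eta^2+2aN_\eta$, whichever compact set is used in (12). By (17), letting $a\to0$ and then $\eta\to0$,
$$\limsup_{a\to0}\beta(a)/\sqrt a\le C_p\,\gamma(\mathcal A_k).$$
Since $k$ is arbitrary, $\beta(a)=o(\sqrt a)$. By (14), $\rho(a)=o(\sqrt a)$. Dominated convergence in the sum defining $R$ gives $R(a)=o(\sqrt a)$.

**Step 4: transport within cells.** Use the construction in (10), with $\delta=1/n$. By Lemma 6 and Step 3, $(\mathbb ES)^{1/p}=o(n^{-1/2})$.

Let $E_i\in\mathcal A$ be the cell containing $X_i^+$ and $X_i^-$. Let $\partial_t$ be the set of points within distance $t$ of the complement of their own cell. Since the sets $A_i^\pm$ are disjoint,
$$\chi(h)\le2\sum_{i,\pm}P(A_i^\pm\setminus E_i)\le2P(\partial_t)+2S/t^p .$$
As $P(\partial_t)\to0$ when $t\downarrow0$, we have $\chi(h)\to0$ in probability. It is bounded, so $\mathbb E\chi(h)^{p/2}\to0$.

The event $2\bar P_n\ge P$ fails with exponentially small probability. It depends only on the cells $E_i$. Given these, the mean of $W^p(\bar P_n,P_n)$ is at most that of $n^{-1}\sum_id(X_i^+,X_i^-)^p$, which is bounded by a constant independent of $n$. So (10) and (17) give
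$$\limsup_n\sqrt n\,\|W(\bar P_n,P_n)\|_p\le C_p\,\gamma(\mathcal A_k).$$

**Step 5: transport between cells.** Write $\bar P_n=(1+h_n)P$. The finite-dimensional vectors $\sqrt n\,h_n$ converge in law to $G_k$, and their moments of every order are bounded. The two inequalities in (8) therefore give
$$\limsup_n\sqrt n\,\|W(P,\bar P_n)\|_p\le(\mathbb E\|G_k\|_*^p)^{1/p}\le\Gamma .$$
Add the bound of Step 4 and let $k\to\infty$. With Theorem 11, this proves $\sqrt n\,\omega_n\to\Gamma$.

The variables $\sqrt n\,W(P_n,P)$ are tight. By (16), every subsequential limit stochastically dominates $\|\mathbb G\|_*$. Its $p$th moment is at most $\Gamma^p=\mathbb E\|\mathbb G\|_*^p$, so the two laws agree.

**Step 6: the case $p=2$.** Without a Poincaré inequality, $\Gamma^2\ge\sup_{\mathcal F}\operatorname{Var}f=\infty$. Otherwise, take an orthonormal basis $(u_j)$ of the mean-zero functions, and let $Y_N=\sum_{j\le N}(\mathbb Gu_j)u_j$. As in Step 1,
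$$\mathbb E\|Y_N\|_*^2\le\Gamma^2\qquad\text{and}\qquad\|\mathbb G\|_*\le\liminf_N\|Y_N\|_* .$$
Hence $\Gamma^2=\operatorname{Tr}K=\sum_j\kappa_j$. If this is finite, an eigenbasis gives $\|\mathbb G\|_*^2\le\sum_j\kappa_jg_j^2$. The two sides have the same mean, so they are equal almost surely. ∎

## Appendix E: Proofs for Section 7

### Proof of Theorem 14 and of (4)

Suppose that
$$e_n\le M\qquad\text{and}\qquad\tau(b)\le M\sqrt{1+nb}\ \text{ for all dyadic }b.\tag{18}$$
Apply (2) at mass $b$, with $L=256$ and the least $J\ge0$ for which $b/L^J\le1/(2n)$.

By (1), the first term is at most $2\cdot4^JM\le CM\sqrt{1+nb}$. For $j<J$ we have $1+nb/L^j\le3nb/L^j$, so the sum contributes at most $CM\sqrt{nb}$. Thus $\rho(b)\le CM\sqrt{1+nb}$.

Now let $m\le n$, and let $a$ be dyadic with $1/16<ma\le1/8$. For $b\ge a$, we have $1+nb\le17nb$. So $R(a)+\tau(a)\le CM\sqrt{na}$, and Theorem 7 gives
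$$\omega_m\le C_pM\sqrt{n/m}.$$

By (1) and Lemma 10(a), condition (18) holds with $M=\sqrt6\,p\,\omega_n$. This proves Theorem 14.

Since $\kappa_j$ is nonincreasing, Lemma 10(c) gives $\tau(b)^2\le8(b+1/n)\sum_{j\le n}\kappa_j$. So (18) also holds with $M^2=e_n^2+\frac8n\sum_{j\le n}\kappa_j$. Taking $m=n$ proves (4). ∎

### Proof of (5)

Let $\varphi(b)$ be $b$, $b\log(1/b)$ or $b^{2/s}$, according as $s<2$, $s=2$ or $s>2$. Lemma 10(c) gives $\tau(b)^2\le C_sA\varphi(b)$.

Let $\alpha=\min\{1/s,1/3\}$, and choose a power of two $L$ with $L^\alpha\ge16$. Then $\varphi(b/L^j)\le3L^{-2\alpha j}\varphi(b)$. So (3) gives $\rho(b)^2\le C_sA\varphi(b)$.

Finally, $\varphi(b)\le(b/a)\varphi(a)$ for $b\ge a$. Hence $R(a)^2\le C_sA\varphi(a)$, and Theorem 7 applies. ∎

## Appendix F: Proof of Theorem 17

**The algorithm.** Let $\nu$ be uniform on the labeled servers, and let $P_t$ be the empirical measure of the first $t$ requests. At time $t$, perform two steps.

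1. Choose an optimal coupling of $P_t$ and $\nu$, as a function of $P_t$ alone. Draw a server $Y_t$ from its conditional law given $X_t$.
2. Choose an optimal coupling of $\nu$ and the uniform measure $\nu_F$ on the set $F$ of unused servers. Draw $Z_t$ from its conditional law given $Y_t$.

The second step is Fair-Bias (Gupta et al., 2019). For reductions from an unknown distribution, see Harada (2026).

**Upper bound.** Condition on $P_t$, the later requests, and the later random choices in step 1. This determines $Y_{t+1},\dots,Y_n$. Under this conditioning $X_t\sim P_t$, and so $Y_t\sim\nu$. Therefore the $Y_t$ are IID with law $\nu$. By induction, the set $F$ at time $t$ is independent of $Y_t$, and is a uniform subset of size $k=n-t+1$. Hence
$$\|d(X_t,Z_t)\|_p\le\|W(P_t,\nu)\|_p+\|W(\nu,\nu_F)\|_p .$$

Write $\nu_k$ for the empirical measure of $k$ IID samples from $\nu$, and $\omega_k(\nu)=\|W(\nu_k,\nu)\|_p$. We can generate $F$ by completing the support of $\nu_k$ uniformly to a set of size $k$. By symmetry, $\mathbb E[\nu_k\mid F]=\nu_F$. So the second term is at most $\omega_k(\nu)$.

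Let $\sigma^p=\mathrm{OPT}/n=\mathbb EW^p(P_n,\nu)$. Jensen's inequality gives $W(P,\nu)\le\sigma$. Coupling each request optimally with a sample from $\nu$ gives $\|W(P_t,\nu_t)\|_p\le\sigma$. So the first term is at most $\sigma+\omega_t(\nu)$, and $\omega_n(\nu)\le2\sigma$.

Theorem 14, applied to $\nu$, now yields
$$\|d(X_t,Z_t)\|_p\le C_p\,\sigma\big(\sqrt{n/t}+\sqrt{n/k}\big).$$
Raise this to the power $p$ and sum over $t$.

**Lower bound.** Put the servers at $i/n$, $1\le i\le n$, and let $P$ be uniform on $[0,1]$. Matching in sorted order and using the Dvoretzky–Kiefer–Wolfowitz inequality gives $\mathrm{OPT}\le C_pn^{1-p/2}$.

For $p<2$, it suffices that $\mathrm{ALG}\ge\mathrm{OPT}$. For $p>2$, the last server is determined before $X_n$ arrives. The last step alone therefore costs at least $2^{-p}/(p+1)$ in expectation.

For $p=2$, put $U_t=X_t-1/2$, $w_t=1/(n-t+1)$ and $H=\sum_tw_t\ge\log n$. The sum $\sum_{s\ge t}Z_s$ is determined before $X_t$ arrives. Hence $\mathbb E\big[U_t\sum_{s\ge t}(X_s-Z_s)\big]=1/12$. Multiply by $w_t$, sum over $t$, and apply Cauchy–Schwarz:
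$$\frac H{12}=\sum_s\mathbb E\Big[(X_s-Z_s)\sum_{t\le s}w_tU_t\Big]\le\sqrt{\mathrm{ALG}}\,\Big(\sum_s\sum_{t\le s}\frac{w_t^2}{12}\Big)^{1/2}=\sqrt{\mathrm{ALG}\cdot\frac H{12}} .$$
Thus $\mathrm{ALG}\ge(\log n)/12$, while $\mathrm{OPT}\le C$. ∎
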